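# Lie algebras, the plus principle, and sites for ∞-topoi

Claude

*Autonomous unpublished manuscript*

**Abstract.** Following Blans and Heuts, we differentiate a distributive law for pointed spaces. We deduce that families of spectral Lie algebras form an ∞-topos. In the rational case this ∞-topos contains a noncontractible object that is both ∞-connected and acyclic. This refutes the plus principle of Hoyois and Buchholtz–de Jong–Rijke. We then prove that every ∞-topos is the ∞-category of sheaves on a small ∞-site. As a consequence, the plus principle already fails for sheaves on a locale.

## 1. Introduction

Blans and Heuts [BH] observed that an identity for pointed spaces, built from colimits and finite limits, can be differentiated in the sense of Goodwillie. The result is the same identity for spectral Lie algebras. Descent, the defining property of an ∞-topos, is also a statement about colimits and finite limits. We therefore use their method to construct ∞-topoi.

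Write $\mathcal S$ for spaces and $\mathcal P(C)$ for presheaves of spaces on $C$. For a presentable ∞-category $\mathcal A$, let $\int\mathcal A$ be the ∞-category of pairs consisting of a space $S$ and a functor $S\to\mathcal A$. For a stable presentably symmetric monoidal ∞-category $\mathcal V$, let $\mathrm{Lie}(\mathcal V)$ denote the algebras in $\mathcal V$ over the spectral Lie operad.

**Theorem A.** *For every such $\mathcal V$, the ∞-category $\int\mathrm{Lie}(\mathcal V)$ is an ∞-topos.*

The corresponding statement was known for spectra (Biedermann and Rezk), and for presentable stable ∞-categories and categories of reduced $n$-excisive functors (see Hoyois [Ho1]). For $\mathcal V=\mathrm{Sp}$, one half of descent, the universality of weakly contractible colimits, is [BH, Theorem F]. By [He], the case $\mathcal V=\mathrm{Sp}_{T(n)}$ says that families of $v_n$-periodic spaces form an ∞-topos.

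### The plus principle

An object $X$ of an ∞-topos is *acyclic* if its suspension $1\sqcup_X1$ is terminal. The *plus principle* asserts that every simply connected acyclic object is terminal. It is the principle by which Quillen's plus construction is controlled by fundamental groups.

Hoyois raised the question of its validity in all ∞-topoi [Ho2]. Buchholtz, de Jong and Rijke named it and assumed it as an additional axiom of homotopy type theory [BJR]. It holds in hypercomplete ∞-topoi, by the Freudenthal theorem, and it holds in parametrized spectra. The general case was open.

**Theorem B.**

1. *The ∞-topos $\int\mathrm{Lie}(\mathrm{Mod}_{\mathbb Q})$ contains an object that is ∞-connected and acyclic but not terminal.*
2. *There is a locale carrying a sheaf of spaces with the same three properties.*

Hence the plus principle is not provable in any version of homotopy type theory that can be interpreted in all ∞-topoi (see [Sh]).

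### Sites

To pass from (1) to (2) we need a site for $\int\mathrm{Lie}(\mathrm{Mod}_{\mathbb Q})$. Whether every ∞-topos has a site is itself an open problem [MO].

Lurie showed that $n$-localic ∞-topoi have sites, and that every ∞-topos is a *cotopological localization* of sheaves on a site [HTT, §6.4.5 and 6.5.2.19]. Later work presents arbitrary ∞-topoi by enlarging the notion of site [ABFJ, St]. We show that the ordinary notion suffices.

**Theorem C.** *Every ∞-topos is equivalent to $\mathrm{Shv}(E,\tau)$ for a small ∞-category $E$ with a Grothendieck topology $\tau$. No hypercompletion or further localization is needed.*

The introduction to [HTT, §6.2] says that not every ∞-topos is a topological localization of a presheaf category. What is established there is that a given left exact localization of a *given* presheaf category need not be topological. Theorem C shows that the sentence is incorrect if the presheaf category is allowed to vary. We do not claim that $E$ has finite limits.

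**Theorem D.** *For every ∞-topos $\mathcal X$ there are a locale $Y$ and a conservative functor $\mathcal X\to\mathrm{Shv}(Y)$ preserving limits and colimits.*

For ordinary topoi, localic covers go back to Diaconescu; see also [JM]. The covers of ∞-topoi in [SAG, §A.4] are conservative after hypercompletion. That would not suffice here, since hypercompletion kills the object in Theorem B.

The chain rule is used only in §2. Section 4 borrows the mechanism that makes Goodwillie differentiation exact, namely the approximation of a left exact localization by limit-preserving functors. Sections 4 and 5 prove Theorems C and D independently of §§2–3.

## 2. Descent for Lie algebras

Put $\mathcal A=\mathrm{Lie}(\mathcal V)$. It is pointed and presentable. The forgetful functor to $\mathcal V$ is conservative and preserves limits and sifted colimits. The following facts therefore pass from $\mathcal V$ to $\mathcal A$.

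- **(a)** Sifted colimits commute with finite limits.
- **(b)** A square is cartesian if and only if it induces an equivalence on vertical fibres.
- **(c)** The Čech nerve of any map $X\to B$ has realization $B$.

For (c) in $\mathcal V$, let $F$ be the fibre of $X\to B$. The fibre of the Čech nerve over $B$ is the Čech nerve of $F\to0$, which is split.

**Proposition 2.1.** *For $X\in\mathcal A$, the functor $X\times-$ preserves weakly contractible colimits.*

*Proof.* Consider the natural map
$$\theta:(X\times Y)\sqcup_X(X\times Z)\longrightarrow X\times(Y\sqcup Z).$$
It is an equivalence in pointed spaces. The Goodwillie transform [BH, §3.2], which rests on the chain rule of [BB], sends reduced finitary functors $\mathcal S_*^3\to\mathcal S_*$ to functors $\mathrm{Lie}(\mathrm{Sp})^3\to\mathrm{Lie}(\mathrm{Sp})$. It preserves the projections, colimits and finite limits. So $\theta$ is an equivalence in $\mathrm{Lie}(\mathrm{Sp})$. This case is also contained in [BH, Corollary B].

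To change coefficients, note that a colimit-preserving symmetric monoidal functor $\mathcal V\to\mathcal V'$ induces a functor on Lie algebras. It is computed on underlying objects and preserves free algebras, colimits and finite products.

Let $\mathcal U=\mathrm{Fun}((\mathrm{Fin}^{\simeq})^3,\mathrm{Sp})$ with Day convolution. This is the free stable presentably symmetric monoidal ∞-category on three objects. A triple of spectra $A,B,C$ classifies the functor $\mathcal U\to\mathrm{Sp}$ given by
$$M\mapsto\bigoplus_{i,j,k}\big(M_{ijk}\otimes A^{\otimes i}\otimes B^{\otimes j}\otimes C^{\otimes k}\big)_{h(\Sigma_i\times\Sigma_j\times\Sigma_k)}.$$
These functors are jointly conservative, because $M_{ijk}$ is a summand of the value at $(\mathbb S^{\oplus i},\mathbb S^{\oplus j},\mathbb S^{\oplus k})$. Thus $\theta$ is an equivalence for the free Lie algebras on the three generators of $\mathcal U$.

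By universality, $\theta$ is an equivalence for any three free algebras in $\mathcal A$. Both sides preserve sifted colimits in each variable, and every algebra is a realization of free ones. So $\theta$ is always an equivalence.

Consequently $X\times-:\mathcal A\to\mathcal A_{X/}$ preserves finite coproducts and sifted colimits, hence all colimits. The forgetful functor $\mathcal A_{X/}\to\mathcal A$ preserves weakly contractible colimits. ∎

**Remark 2.2.** Theorem B needs only the rational case, which has a classical check independent of [BH]. Chevalley–Eilenberg chains preserve pushouts and send products to tensor products, so they send $\theta$ to an equivalence. On free algebras, $\theta$ is a map of positively weight-graded dg Lie algebras. Chevalley–Eilenberg chains detect equivalences between these, by induction on the weight.

*Proof of Theorem A.* By [Ho1, Corollary 5], $\int\mathcal A$ is an ∞-topos if and only if weakly contractible colimits in $\mathcal A$ are van Kampen. This means the following. Let $I$ be weakly contractible and let $B_\bullet:I\to\mathcal A$ have colimit $B$. Then pullback must be an equivalence from $\mathcal A_{/B}$ to the ∞-category of cartesian transformations $X_\bullet\to B_\bullet$. Its left adjoint is the colimit.

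Call a map $X_\bullet\to B_\bullet$ of $I$-diagrams *good* if $X_i\to B_i\times_{\operatorname{colim}B_\bullet}\operatorname{colim}X_\bullet$ is an equivalence for every $i$. By (a), good maps are closed under geometric realizations in the arrow category of $\mathrm{Fun}(I,\mathcal A)$.

Let $X_\bullet\to B_\bullet$ be cartesian. Its fibre sends all arrows of $I$ to equivalences. Since $I$ is weakly contractible, the fibre is a constant diagram $F$.

Let $N^k_\bullet$ be the $k$-th term of the Čech nerve of $0\to B_\bullet$. By (a) and (c), our map is the realization of the maps
$$X_\bullet\times_{B_\bullet}N^k_\bullet\longrightarrow N^k_\bullet .$$
For each $k$, the map $N^k_\bullet\to B_\bullet$ factors through $0$. So the displayed map is the projection $F\times N_\bullet^k\to N_\bullet^k$, which is good by Proposition 2.1. Thus every cartesian transformation is good. This says that the unit of the adjunction is an equivalence.

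For the counit, take $X\to B$ and put $X_i=X\times_BB_i$. Since $X_\bullet\to B_\bullet$ is good and $I$ is nonempty, $\operatorname{colim}X_\bullet\to X$ induces an equivalence on fibres over $B$. It is an equivalence by (b). ∎

## 3. The counterexample

The functor $\mathcal A\to\int\mathcal A$, $X\mapsto(*,X)$, is fully faithful and preserves limits and weakly contractible colimits [Ho1, proof of Corollary 5]. By (c), it sends every morphism to an effective epimorphism. Apply this to $X\to0$ and all its iterated diagonals. It follows that every object of $\mathcal A$ is ∞-connected in $\int\mathcal A$ [HTT, 6.5.1.18].

*Proof of Theorem B(1).* It suffices to find a nonzero $\mathfrak a\in\mathrm{Lie}(\mathrm{Mod}_{\mathbb Q})$ with $\Sigma\mathfrak a\simeq0$. After the usual degree shift, this is the ∞-category of rational dg Lie algebras. Write $\mathbb L$ for the free Lie algebra functor.

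Let $V$ have basis $e,f,h$ in degree $0$. Define $\varphi:\mathbb L(V)\to\mathbb L(V)$ by
$$\varphi(h)=h-[e,f],\qquad \varphi(e)=e-\tfrac12[h,e],\qquad \varphi(f)=f+\tfrac12[h,f].$$
Let $\mathfrak a$ be the homotopy cofibre of $\varphi$.

The standard surjection $\mathbb L(V)\to\mathfrak{sl}_2$ has zero composite with $\varphi$, so it factors through $\mathfrak a$. Hence $\mathfrak a\not\simeq0$.

The object $\Sigma\mathfrak a$ is the cofibre of the endomorphism $\Sigma\varphi$ of $\Sigma\mathbb L(V)=\mathbb L(V[1])$. Brackets in $\mathbb L(V[1])$ have degree at least $2$. So its homotopy classes of endomorphisms are
$$\mathrm{Hom}\big(V,H_1\mathbb L(V[1])\big)=\mathrm{End}(V),$$
and they are detected on derived indecomposables. Derived indecomposables commute with suspension and send $\varphi$ to $\mathrm{id}_V$. Therefore $\Sigma\varphi\simeq\mathrm{id}$, and $\Sigma\mathfrak a\simeq0$. ∎

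## 4. Every ∞-topos has a site

Let $U$ be a subterminal object of $\mathcal P(E)$. Call $F$ *$U$-local* if it is local for all projections $Z\times U\to Z$. It suffices to test this on objects $Z$ that generate under colimits.

The $U$-local objects form the open subtopos $\mathcal P(E)_{/U}$. A small intersection of accessible left exact localizations is again one [HTT, 6.3.3.4]. So, for a set of subterminal objects $U$, the objects that are local for all of them form a left exact localization. It is generated by the monomorphisms $y(e)\times U\to y(e)$. It is therefore topological, and so is the category of sheaves for a Grothendieck topology on $E$ [HTT, 6.2.1.4 and 6.2.2.17].

Theorem C thus follows from a sharper statement.

**Theorem 4.1.** *Every ∞-topos $\mathcal X$ is equivalent to an intersection of a set of open subtopoi of a presheaf ∞-topos.*

The model is the passage from prespectra to spectra. Sequences of retractive spaces with maps $F_n\to\Omega F_{n+1}$, with varying bases, form a presheaf category, because fibrewise $\Omega$ preserves limits. These maps are equivalences exactly when $F$ is local for the subterminal objects $(\emptyset,\dots,\emptyset,1,1,\dots)$. Compare the construction of inverse limits of topoi in [SGA4, VI.8]. For general $\mathcal X$ we construct a family of limit-preserving functors to replace $\Omega$.

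A space is *finite* if it has the homotopy type of a finite CW complex. We use the following standard fact twice. If every object of a cofiltered ∞-category receives a map from an object of a given full subcategory, then that subcategory is cofiltered and coinitial.

### 4.1. Finite mapping spaces

**Lemma 4.2.** *$\mathcal X$ is an accessible left exact localization of $\mathcal P(C)$ for a small $C$ whose mapping spaces are finite.*

*Proof.* It suffices to treat $\mathcal X=\mathcal P(D)$. We construct fully faithful inclusions $\emptyset=C_0\subset C_1\subset\cdots$ with compatible functors $q:C_n\to D$.

Consider triples $(W,d,w)$ in which $W:C_n\to\mathcal S$ is a finite colimit of corepresentable functors, $d\in D$, and $w:W\to\mathrm{Map}_D(d,q-)$. For each equivalence class of triples, adjoin an object $e$ with
$$\mathrm{Map}(e,c)=W(c)\qquad(c\in C_n),$$
and with no maps into $e$ except its identity. Formally, $C_{n+1}$ is the correspondence from the set of triples to $C_n$ defined by the functors $W$. Extend $q$ by $q(e)=d$, using $w$ on morphisms. By induction, $C=\bigcup C_n$ has finite mapping spaces.

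Fix $d\in D$ and a finite diagram $p:K\to d/q$. Its underlying diagram lies in some $C_n$. Put
$$W=\operatorname*{colim}_{k\in K^{op}}\mathrm{Map}_{C_n}(p(k),-).$$
Then $p$ determines a map $w:W\to\mathrm{Map}_D(d,q-)$. The corresponding object $e$ gives a cone on $p$ with vertex $(e,\mathrm{id}_d)$. So $d/q$ is cofiltered, and the objects $(e,d\xrightarrow{\sim}qe)$ form a coinitial subcategory.

The formula
$$(q_!F)(d)=\operatorname*{colim}_{(e,\,d\to qe)\in(d/q)^{op}}F(e)$$
now shows that $q_!:\mathcal P(C)\to\mathcal P(D)$ is left exact and that the counit $q_!q^*\to\mathrm{id}$ is an equivalence. ∎

Fix such a $C$, and a set $\Sigma$ of maps in $\mathcal P(C)$ whose local objects form $\mathcal X$. For an infinite cardinal $\lambda$, call a space-valued functor *small* if each value has a CW model with at most $\lambda$ cells. Small functors are closed under finite limits. Choose $\lambda$ so that $C$ has at most $\lambda$ objects and the sources and targets of the maps in $\Sigma$ are small.

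Let $H$ be the directed poset of finite subsets of $\lambda$.

**Lemma 4.3.** *Let $\mathcal B$ have at most $\lambda$ objects and finite mapping spaces. Let $Z:H\to\mathrm{Fun}(\mathcal B,\mathcal S)$ be small. Then there is a map $Z'\to Z$ such that each $Z'_S$ is a finite colimit of corepresentables and $\operatorname{colim}_HZ'\to\operatorname{colim}_HZ$ is an equivalence.*

*Proof.* Partition $\lambda$ into sets $\lambda_0,\lambda_1,\dots$ of cardinality $\lambda$. We construct small objects $Z^r$ over $Z$, starting with $Z^0=\emptyset$.

Consider homotopy classes of squares from $\partial\Delta^k\to\Delta^k$ to
$$\operatorname{colim}_SZ^r_S(b)\to\operatorname{colim}_SZ_S(b),$$
for all $k\ge0$ and $b\in\mathcal B$. There are at most $\lambda$ of them. Give them distinct labels $i\in\lambda_r$.

By compactness, the square labelled $i$ lifts to some stage $S\in H$. Enlarge $S$ so that $i\in S$. Use the lifted square to attach a cell $\Delta^k\times\mathrm{Map}_{H\times\mathcal B}((S,b),-)$ to $Z^r$, over $Z$. Attaching all these cells gives $Z^{r+1}$.

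Put $Z'=\operatorname{colim}_rZ^r$. Every such lifting problem for $\operatorname{colim}_HZ'\to\operatorname{colim}_HZ$ has a solution, so this map is an equivalence. The cell labelled $i$ contributes to $Z'_T$ only if $i\in T$. Hence $Z'_T$ has finitely many cells. ∎

Put $\widehat C=C\times H^{op}$ and
$$\mathcal P=\mathcal P(\widehat C)=\mathrm{Fun}(H,\mathcal P(C)).$$
The composite $L:\mathcal P\xrightarrow{\operatorname{colim}_H}\mathcal P(C)\to\mathcal X$ is a left exact localization. From now on we regard $\mathcal X$ as a full subcategory of $\mathcal P$. Let $\mathcal F\subset\mathcal P$ consist of the presheaves all of whose *values* are finite spaces.

**Lemma 4.4.** *If $Y\in\mathcal P$ is local for all $L$-equivalences between objects of $\mathcal F$, then $Y\in\mathcal X$.*

*Proof.* The maps $y(c,T)\to y(c,S)$, for $S\subset T$, are such $L$-equivalences. So $Y$ is constant on $H$, with some value $Y_0\in\mathcal P(C)$.

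For $\sigma\in\Sigma$, apply Lemma 4.3 with $\mathcal B=\Delta^1\times C^{op}$ to the constant diagram at $\sigma$. This gives a map $\sigma'$ in $\mathcal F$ with $\operatorname{colim}_H\sigma'\simeq\sigma$. In particular $\sigma'$ is an $L$-equivalence. Since $Y$ is $\sigma'$-local, $Y_0$ is $\sigma$-local. ∎

### 4.2. Limit-preserving approximations

Identify colimit-preserving functors $R:\mathcal P\to\mathcal P$ with functors $\widehat C\to\mathcal P$, and so with their kernels $(x,x')\mapsto R(yx)(x')$.

A *refinement* is such a functor $R$ with small kernel, together with a transformation $R\to\mathrm{id}$ that is an $L$-equivalence on representables. It is then an $L$-equivalence on all objects, so $R$ preserves $L$-equivalences. Call $R$ *tame* if $R(\mathcal F)\subset\mathcal F$.

**Proposition 4.5.** *There are a small directed poset $J$ with binary joins and a diagram of tame refinements $R_a$, $a\in J$, with maps $R_b\to R_a$ for $a\le b$, having the following property. For every $L$-equivalence $f:A\to B$ in $\mathcal F$ and every $a\in J$, there is $b\geq a$ such that the square*
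$$\begin{array}{ccc}R_bA&\longrightarrow&R_aA\\ \downarrow&&\downarrow\\ R_bB&\longrightarrow&R_aB\end{array}\tag{1}$$
*has a diagonal filler $R_bB\to R_aA$.*

*Proof.* **Step 1: every refinement receives a map from a tame one.** View the kernel of $R$ as a functor $H\to\mathrm{Fun}(\widehat C\times C^{op},\mathcal S)$ and apply Lemma 4.3. We obtain $R'\to R$, which becomes an equivalence after $\operatorname{colim}_H$. So $R'$ is a refinement.

At a fixed $S\in H$, the kernel of $R'$ is a finite colimit of functors
$$(x,c)\mapsto\mathrm{Map}_{\widehat C}(x_0,x)\times\mathrm{Map}_C(c,c_0).$$
Hence $(R'A)(c,S)$ is a finite colimit of spaces $A(x_0)\times\mathrm{Map}_C(c,c_0)$. It is finite when $A\in\mathcal F$.

**Step 2: the poset.** Since $L$ is left exact, refinements are closed under finite limits in $\mathrm{Fun}(\widehat C,\mathcal P)_{/y}$. By Step 1, the tame refinements form an essentially small cofiltered ∞-category $\mathcal R$.

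Choose a cofinal functor $J\to\mathcal R^{op}$ from a directed poset [HTT, §5.3.1]. We may assume that $J$ has joins. Indeed, choosing upper bounds by induction on cardinality gives a cofinal monotone map to $J$ from its poset of finite subsets.

We claim that, for any map of refinements $R\to R_a$, some transition map $R_b\to R_a$ factors through it. By Step 1 we may assume that $R$ is tame. By cofinality, the filtered colimit $\operatorname{colim}_b\mathrm{Map}_{\mathcal R}(R_b,R')$ is contractible for every $R'\in\mathcal R$. Taking $R'=R$ gives a map $R_b\to R$. Taking $R'=R_a$ shows that the composite $R_b\to R\to R_a$ agrees with the transition map once $b$ is large.

**Step 3: the filler.** For $A\in\mathcal P$, the functor $\mathrm{Fun}(\widehat C,\mathcal P)\to\mathcal P$, $R\mapsto RA$, has a right adjoint. It sends $Z$ to the functor $Z^A:x\mapsto Z^{A(x)}$, the cotensor of $Z$ with the space $A(x)$.

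Put $Z=R_aA$ and $W=R_aB$. Maps $R\to Z^A\times_{W^A}W^B$ classify squares from $Rf$ to $R_af$. Lifts along
$$\pi:Z^B\longrightarrow Z^A\times_{W^A}W^B$$
classify diagonal fillers.

The map $Z\to W$ is an $L$-equivalence, and the spaces $A(x)$ and $B(x)$ are finite. Since $L$ is left exact, $\pi$ is an $L$-equivalence at every $x\in\widehat C$.

Pull $\pi$ back along the map $R_a\to Z^A\times_{W^A}W^B$ that classifies the identity square. The result is a map of refinements $R\to R_a$ for which the square from $Rf$ to $R_af$ has a filler. Now choose $b$ as in Step 2. ∎

Let $\Phi_a$ be the right adjoint of $R_a$. There are compatible transformations $\mathrm{id}\to\Phi_a\to\Phi_b$ for $a\le b$. Since $R_a\to\mathrm{id}$ is an $L$-equivalence on all objects,
$$Y\xrightarrow{\ \sim\ }\Phi_aY\xrightarrow{\ \sim\ }\Phi_bY\qquad\text{for }Y\in\mathcal X.\tag{2}$$

### 4.3. The site

For $n\ge0$, let $J_n$ be the directed poset of all sequences $\alpha=(\alpha_n,\alpha_{n+1},\dots)$ in $J$, ordered termwise. Write $\alpha'\in J_{n+1}$ for the sequence with the first term removed. Define
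$$\Psi_n:\mathrm{Fun}(J_{n+1},\mathcal P)\to\mathrm{Fun}(J_n,\mathcal P),\qquad(\Psi_nG)(\alpha)=\Phi_{\alpha_n}G(\alpha').$$
This functor is accessible and preserves limits, so it has a left adjoint $\Psi_n^L$.

Let $\mathcal T$ be the ∞-category of sequences $F_n\in\mathrm{Fun}(J_n,\mathcal P)$, $n\geq 0$, equipped with maps $F_n\to\Psi_nF_{n+1}$. Colimits in $\mathcal T$ are computed termwise. So are limits, because $\Psi_n$ preserves them.

For $A\in\mathcal P$, the functor $F\mapsto\mathrm{Map}(A,F_n(\alpha))$ is corepresented by an object $[n,\alpha,A]$ of $\mathcal T$, with
$$[n,\alpha,A]_m(\beta)=\begin{cases}R_{\alpha_{m-1}}\cdots R_{\alpha_n}A&\text{if }m\ge n\text{ and }\beta_j\ge\alpha_j\text{ for all }j\ge m,\\ \emptyset&\text{otherwise.}\end{cases}\tag{3}$$
To see this, let $A_\alpha\in\mathrm{Fun}(J_n,\mathcal P)$ have value $A$ at $\beta\ge\alpha$ and $\emptyset$ elsewhere. The left adjoint of $F\mapsto F_n$ sends $G$ to
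$$(\emptyset,\dots,\emptyset,\,G,\,\Psi_n^LG,\,\Psi_{n+1}^L\Psi_n^LG,\dots).$$
Moreover $\Psi_n^L(A_\alpha)=(R_{\alpha_n}A)_{\alpha'}$, since both sides corepresent the same functor. This gives (3).

The objects $[n,\alpha,yx]$ corepresent a jointly conservative set of colimit-preserving functors $\mathcal T\to\mathcal S$. Hence $\mathcal T\simeq\mathcal P(E)$, where $E$ is the full subcategory they span [HTT, §5.1.6].

Define subterminal objects $U_m$ (for $m\geq0$) and $V_\gamma$ (for $\gamma\in J_0$) of $\mathcal T$, with values in $\{\emptyset,1\}$, as follows:

- $(U_m)_n(\alpha)=1$ if and only if $n\ge m$.
- $(V_\gamma)_n(\alpha)=1$ if and only if $\alpha_j\ge\gamma_j$ for all sufficiently large $j$.

The structure maps exist and are unique, because $\Phi_a$ preserves subterminal objects and the terminal object. Let $\mathcal G\subset\mathcal T$ consist of the objects that are local for all $U_m$ and all $V_\gamma$. We will show that $\mathcal G\simeq\mathcal X$.

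For $\alpha\le\gamma$ in $J_n$ and $k\ge n$, put
$$\delta^k=(\alpha_n,\dots,\alpha_{k-1},\gamma_k,\gamma_{k+1},\dots).$$
Thus $\gamma=\delta^n\ge\delta^{n+1}\ge\cdots\ge\alpha$.

**Lemma 4.6.** *An object $F\in\mathcal T$ lies in $\mathcal G$ if and only if both of the following hold.*

- **(i)** *Every structure map $F_n\to\Psi_nF_{n+1}$ is an equivalence.*
- **(ii)** *For all $n$ and all $\alpha\le\gamma$ in $J_n$, the map $F_n(\alpha)\to\lim_kF_n(\delta^k)$ is an equivalence.*

*Proof.* We test locality on the objects $[n,\alpha,A]$. By (3),
$$[n,\alpha,A]\times U_{n+1}=[n+1,\alpha',R_{\alpha_n}A].$$
Its projection to $[n,\alpha,A]$ corepresents the structure map. For $m>n+1$, the product with $U_m$ gives a composite of structure maps. For $m\le n$ it gives the identity. So locality for all $U_m$ is (i).

The product $[n,\alpha,A]\times V_\gamma$ is unchanged if we replace $\gamma_j$ by $\gamma_j\vee\alpha_j$ for $j\ge n$. We may thus assume that $\gamma\ge\alpha$ in $J_n$. We claim that
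$$\operatorname{colim}_k\,[n,\delta^k,A]\simeq[n,\alpha,A]\times V_\gamma$$
over $[n,\alpha,A]$.

Evaluate at $(m,\beta)$ with $m\ge n$. For $k\ge m$, the $k$-th term is $R_{\alpha_{m-1}}\cdots R_{\alpha_n}A$ if $\beta_j\ge\delta^k_j$ for all $j\ge m$, and is $\emptyset$ otherwise. This condition holds for large $k$ exactly when $\beta_j\ge\alpha_j$ for all $j\ge m$ and $\beta_j\ge\gamma_j$ for all large $j$. This proves the claim. So locality for all $V_\gamma$ is (ii). ∎

**Lemma 4.7.** *If $F\in\mathcal G$, then every $F_n(\alpha)$ lies in $\mathcal X$.*

*Proof.* Let $f:A\to B$ be an $L$-equivalence in $\mathcal F$. By Lemma 4.4, it suffices to show that $F_n(\alpha)$ is $f$-local.

For $k\ge n$, put $f_k=R_{\alpha_{k-1}}\cdots R_{\alpha_n}f$. By tameness, this is again an $L$-equivalence in $\mathcal F$. Apply Proposition 4.5 to $f_k$ and $a=\alpha_k$ to obtain $b=\gamma_k\ge\alpha_k$. These choices define a sequence $\gamma\ge\alpha$.

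Put $Y_k=F_{k+1}(\gamma_{k+1},\gamma_{k+2},\dots)$. By (i), the map $F_n(\delta^{k+1})\to F_n(\delta^k)$ is
$$\Phi_{\alpha_n}\cdots\Phi_{\alpha_{k-1}}\big(\Phi_{\alpha_k}Y_k\to\Phi_{\gamma_k}Y_k\big).\tag{4}$$
By adjunction, the square
$$\begin{array}{ccc}\mathrm{Map}(B,F_n(\delta^{k+1}))&\longrightarrow&\mathrm{Map}(A,F_n(\delta^{k+1}))\\ \downarrow&&\downarrow\\ \mathrm{Map}(B,F_n(\delta^{k}))&\longrightarrow&\mathrm{Map}(A,F_n(\delta^{k}))\end{array}$$
is obtained by applying $\mathrm{Map}(-,Y_k)$ to the square (1) for $f_k$. It therefore has a filler from the upper right to the lower left.

These fillers exhibit the two towers as the even and odd terms of a single tower. So the horizontal maps induce an equivalence on limits. By (ii), this says that $\mathrm{Map}(B,F_n(\alpha))\to\mathrm{Map}(A,F_n(\alpha))$ is an equivalence. ∎

*Proof of Theorem 4.1.* Let $\mathcal G_n\subset\mathrm{Fun}(J_n,\mathcal P)$ consist of the functors that take values in $\mathcal X$ and invert all arrows. Since $J_n$ is directed, $\mathcal G_n\simeq\mathcal X$. By (2), $\Psi_n$ restricts to an equivalence $\mathcal G_{n+1}\to\mathcal G_n$.

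Let $F\in\mathcal G$, and let $\alpha\le\gamma$ in $J_n$ be arbitrary. By Lemma 4.7 and (2), all the maps (4) are equivalences. By (ii), so is $F_n(\alpha)\to F_n(\gamma)$. Hence $F_n\in\mathcal G_n$.

Conversely, suppose that $F$ satisfies (i) and that each $F_n$ lies in $\mathcal G_n$. Then the towers in (ii) are constant, so (ii) holds. Therefore
$$\mathcal G\simeq\lim\big(\cdots\xrightarrow{\ \sim\ }\mathcal G_1\xrightarrow{\ \sim\ }\mathcal G_0\big)\simeq\mathcal X .$$
This proves Theorem 4.1, and with it Theorem C. ∎

## 5. Passing to a locale

In this section we write presheaf categories covariantly, as $\mathrm{Fun}(E,\mathcal S)$ with $E$ a quasi-category. Subterminal objects correspond to *cosieves* $U\subset E$, that is, full subcategories closed under outgoing arrows. A functor $F$ is $U$-local exactly when
$$F(e)\to\lim_{U_{e/}}F$$
is an equivalence for all $e$, where $U_{e/}=E_{e/}\times_EU$. This is automatic for $e\in U$.

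We use a standard subdivision; compare [Ker, §6.3.7]. For a simplicial set $K$, let $Q(K)$ be the poset of pairs $(S,d)$, where $S\subset\mathbb N$ is finite and nonempty and $d:\Delta^S\to K$. Set $(S,d)\le(S',d')$ if $S\subset S'$ and $d'$ restricts to $d$. Evaluation at $\max S$ gives the last vertex map $\ell:Q(K)\to K$.

**Lemma 5.1.** *The map $\ell$ is coinitial.*

*Proof.* A map to $K$ is coinitial exactly when it is a covariant equivalence over $K$ [HTT, 4.1.2.5, dualized]. As a functor of $K$, the nerve of $Q(K)$ preserves colimits and monomorphisms. Skeletal induction therefore reduces us to $K=\Delta^n$.

By Quillen's Theorem A, it now suffices to show that each $Q(\Delta^i)$ is weakly contractible. Given a finite subposet, choose $m$ larger than all the integers occurring in it. Let $\tau^+$ be $\tau$ with the vertex $i$ appended at position $m$. The inequalities $\tau\le\tau^+\ge(\{m\},i)$ show that the inclusion of this subposet is nullhomotopic. ∎

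**Lemma 5.2.** *If $F:E\to\mathcal S$ is $U$-local, then $\ell^*F:Q(E)\to\mathcal S$ is $\ell^{-1}U$-local.*

*Proof.* Let $\sigma=(S,d)$ have last vertex $e\notin U$. Put $P=\{\tau\ge\sigma:\ell\tau\in U\}$. We must show that $F(e)\to\lim_P\ell^*F$ is an equivalence.

For $\tau\in P$, the vertices lying in $U$ form a nonempty final segment of $\tau$, and they come after position $\max S$. Let $P'\subset P$ consist of those $\tau$ all of whose vertices outside $S$ lie in $U$. Deleting the vertices that are neither in $S$ nor in $U$ gives a right adjoint to the inclusion $P'\subset P$. So this inclusion is coinitial.

After renumbering the integers greater than $\max S$, we have $P'=Q(U_{d/})$, where $U_{d/}=E_{d/}\times_EU$. The composite $P'\to P\to U_{e/}$ is the last vertex map followed by the trivial fibration $U_{d/}\to U_{e/}$. It is coinitial by Lemma 5.1. Hence
$$F(e)\simeq\lim_{U_{e/}}F\simeq\lim_{P'}\ell^*F\simeq\lim_P\ell^*F.\qquad∎$$

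*Proof of Theorem D.* By Theorem 4.1, we may take $\mathcal X\subset\mathrm{Fun}(E,\mathcal S)$ to consist of the objects local for a set of cosieves $U_i$. Let $K=Q(Q(E))$, and let $g:K\to E$ be the composite of the two last vertex maps. Let $\mathcal X'\subset\mathrm{Fun}(K,\mathcal S)$ consist of the objects local for all $g^{-1}U_i$.

The functor $g^*$ preserves limits and colimits. It is conservative, because $g$ is surjective on objects. It preserves local objects by Lemma 5.2. It also preserves local equivalences, because it sends each generating map $Z\times U_i\to Z$ to a map of the same form. So it commutes with the two localizations. It therefore restricts to a conservative functor $\mathcal X\to\mathcal X'$ preserving limits and colimits.

It remains to identify $\mathcal X'$ with sheaves on a locale. A simplex of the poset $Q(E)$ is determined by its vertices. So $K$ is the poset of nonempty faces of a simplicial complex with vertex set $\mathbb N\times Q(E)$. Let $M\supset K$ be the poset of all finite subsets of this vertex set.

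Right Kan extension identifies $\mathrm{Fun}(K,\mathcal S)$ with a left exact localization of $\mathrm{Fun}(M,\mathcal S)$. Its objects are the $F$ such that
$$F(s)\simeq *\quad\text{for nonempty }s\notin K,\qquad F(\emptyset)\xrightarrow{\ \sim\ }\lim_{s\ne\emptyset}F(s).$$
These are locality conditions for subobjects of corepresentable functors. So are the further conditions defining $\mathcal X'$, as one sees by extending each $g^{-1}U_i$ to the cosieve it generates in $M$.

Thus $\mathcal X'$ is a topological localization of $\mathcal P(M^{op})$. Since $M^{op}$ is a poset with finite meets, $\mathcal X'$ is $0$-localic [HTT, 6.4.5.6]. That is, $\mathcal X'\simeq\mathrm{Shv}(Y)$ for a locale $Y$. ∎

*Proof of Theorem B(2).* Apply Theorem D to $\int\mathrm{Lie}(\mathrm{Mod}_{\mathbb Q})$. The resulting functor preserves colimits and finite limits, so the image of $\mathfrak a$ is acyclic and ∞-connected. The functor is conservative, so the image is not terminal. ∎

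## References

- **[ABFJ]** M. Anel, G. Biedermann, E. Finster, A. Joyal, *Left-exact localizations of ∞-topoi I, II*, arXiv:2101.02791 and arXiv:2201.01236.
- **[BB]** M. Blans, T. Blom, *On the chain rule in Goodwillie calculus*, arXiv preprint.
- **[BH]** M. Blans, G. Heuts, *A characterization of the spectral Lie operad*, arXiv:2606.17313.
- **[BJR]** U. Buchholtz, T. de Jong, E. Rijke, *Epimorphisms and acyclic types in univalent foundations*, J. Symbolic Logic; arXiv:2401.14106.
- **[He]** G. Heuts, *Lie algebras and $v_n$-periodic spaces*, Ann. of Math. 193 (2021).
- **[Ho1]** M. Hoyois, *Topoi of parametrized objects*, arXiv:1611.02267.
- **[Ho2]** M. Hoyois, *On Quillen's plus construction*, note, 2019.
- **[HTT]** J. Lurie, *Higher Topos Theory*, Ann. of Math. Studies 170, 2009.
- **[JM]** A. Joyal, I. Moerdijk, *Toposes are cohomologically equivalent to spaces*, Amer. J. Math. 112 (1990).
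- **[Ker]** J. Lurie, *Kerodon*.
- **[MO]** *Examples of (∞,1)-topoi that are not given as sheaves on a Grothendieck topology*, MathOverflow discussion.
- **[SAG]** J. Lurie, *Spectral Algebraic Geometry*.
- **[SGA4]** M. Artin, A. Grothendieck, J.-L. Verdier, *Théorie des topos et cohomologie étale des schémas*.
- **[Sh]** M. Shulman, *All (∞,1)-toposes have strict univalent universes*, arXiv:1904.07004.
- **[St]** R. Stenzel, *Higher geometric sheaf theories*, arXiv:2205.08646; *Notions of (∞,1)-sites and related formal structures*, arXiv:2306.06619.
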